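\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bKH}{\mathbf{KH}}
\newcommand{\bPic}{\mathbf{Pic}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\Xb}{\overline{X}}
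\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\title{The motivic Adams conjecture over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the motivic Adams conjecture over every quasi-compact quasi-separated scheme, for perfect complexes and for higher $K$-theory classes, with no prime inverted. For Noetherian schemes of dimension $d$ we find the optimal exponent on $K_0$: it is the $k$-primary part of an Atiyah--Todd number. The main tool is a transfer that is defined over the integers and needs no dualizability. We also obtain James periodicity over the integers.
\end{abstract}

\maketitle

\section{Introduction}

Adams conjectured in \cite{Ad1} that, for a vector bundle $E$ over a finite complex, the spherical fibrations of $E$ and of $\psi^kE$ agree stably after multiplication by a power of $k$. This was proved by Quillen \cite{Qu} and Sullivan \cite{Su}, and again by Becker and Gottlieb \cite{BG} by means of their transfer.

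In motivic homotopy theory the spherical fibration of a vector bundle $\cE$ over a scheme $S$ is replaced by the Thom spectrum $\Th(\cE)$, an invertible object of $\SH(S)$. Ananyevskiy, Elmanto, R\"ondigs and Yakerson \cite{AERY} formulated the motivic Adams conjecture and proved the following. Let $S$ be a scheme over a field of exponential characteristic $e$ that is regular or admits a Jouanolou device. Then $\Th(k^N\otimes\cE)\cong\Th(k^N\otimes\psi^k\cE)$ in $\SH(S)[\frac1e]$ for some $N$. They avoid inverting $e$ when $k$ is a power of $e$ up to sign. They also observe that one could avoid it in general if the variety of maximal tori of $\GL_r$ were known to be strongly dualizable. To our knowledge this is the strongest result so far.

We remove the base field, the inversion of $e$, and the hypotheses on $S$. Write $J\colon K_i(S)\to\pi_i\bPic(\SH(S))$ for the motivic $J$-homomorphism, so that $J(\cE)$ is the class of $\Th(\cE)$.

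\begin{thm*}[Theorem~\ref{thm:Adams}]
Let $S$ be a quasi-compact quasi-separated scheme, $k\neq0$ an integer, $i\ge0$ and $x\in K_i(S)$. Then $k^NJ(\psi^kx-x)=0$ for some $N\ge0$. In particular, for every vector bundle $\cE$ over $S$ there is an $N$ such that $\Th(k^N\otimes\cE)\cong\Th(k^N\otimes\psi^k\cE)$ in $\SH(S)$.
\end{thm*}

The exponent can be made explicit. Define $b_d$ by
\[
v_p(b_d)=\max\{\,i+v_p(i)\;:\;1\le i\le d/(p-1)\,\}\quad\text{for all primes }p,
\]
where the maximum of the empty set is $0$. Thus $b_1=2$, $b_2=b_3=24$ and $b_4=b_5=2880$. This is the Atiyah--Todd number $M_{d+1}$, the order of the spherical fibration of the Hopf bundle over $\C\mathrm P^d$ \cite{AT,AW}. Put $b_d(k)=\prod_{p\mid k}p^{v_p(b_d)}$.

\begin{thm*}[Theorem~\ref{thm:optimal}]
Let $S$ be a Noetherian scheme of dimension at most $d$, let $x\in K_0(S)$ and $k\ne0$. Then $b_d(k)\,J(\psi^kx-x)=0$. For $S=\PP^d_\C$ and $x=\cO(1)$ the order of $J(\psi^kx-x)$ is exactly $b_d(k)$.
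\end{thm*}

\noindent So for $d\ge1$ one may take $N=d+\lfloor\log_2d\rfloor$, whatever $k$, $S$ and $x\in K_0(S)$ are. We give two applications. On Grassmannians over $\Z$ the motivic and topological $J$-homomorphisms have the same kernel up to a factor $2$ (Corollary~\ref{cor:top}). James periodicity, which \cite{AERY} leaves for future work, holds over $\Z$ with the classical period (Corollary~\ref{cor:James}). For the role of the numbers $b_d$ in the theory of stably free modules, see \cite{GaWi}.

\begin{rem}[What is not proved]
We treat the analog of the complex Adams conjecture, one class at a time. We do not prove a Hermitian version, nor an analog of the infinite loop statement of \cite{Fr}.
\end{rem}

The outline of our proof is that of \cite{AERY}, which goes back to Becker--Gottlieb and to E.~H.~Brown: reduce the structure group by a transfer, apply norms along finite \'etale covers, and conclude with a mod $k$ Dold theorem. We work on Grassmannians over $\Z$ and treat each prime $\ell\nmid k$ separately. There are three steps.

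\textbf{(1)} A Dold theorem over $\Z$ (Theorem~\ref{thm:Dold}). One morphism $\one\to\Th(x)$ whose degree has rank prime to $\ell$ forces $J(x)$ to have order prime to $\ell$. No condition on signatures is needed.

\textbf{(2)} A transfer for $\GL_{\ell m}/(\GL_m\wr\,\Z/\ell)$ over $\Z[\zeta_\ell]$ (Theorem~\ref{thm:Brown}). This is the main new point. The motivic Becker--Gottlieb transfer \cite{Ho14,Le} requires dualizability. We use a compactly supported Euler class in its place. We compactify the variety so that its boundary consists of nilpotent endomorphisms, and show that a moment map has no zeros on this boundary in any characteristic, including $\ell$.

\textbf{(3)} An induction on the rank, followed by the passage from Grassmannians to arbitrary schemes through homotopy $K$-theory (Section~\ref{sec:Adams}).

The optimal exponent then comes from a computation in the $K$-theory of $\PP^d$, given in Appendix~\ref{app}. Our notation is as follows.

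\smallskip
\begin{tabular}{l|l}
$\HH(S)$, $\SH(S)$ & the unstable and stable motivic homotopy categories\\
$\one^0(S)$ & the commutative ring $\End_{\SH(S)}(\one_S)$\\
$\bK$, $\bKH$ & the $K$-theory space of perfect complexes, the homotopy $K$-theory space\\
$\bPic$ & the presheaf $S\mapsto\bPic(\SH(S))$ of spaces of invertible objects\\
$n\otimes\cE$ & the $n$-fold direct sum of a (virtual) vector bundle $\cE$\\
$\Gr(r,n)$ & the Grassmannian over $\Z$, with tautological bundle $\cE$ of rank $r$\\
$k$, $\ell$ & a nonzero integer, a prime
\end{tabular}

\section{Preliminaries on the $J$-homomorphism}

This section collects the standard results that we use, a nilpotence lemma, and the reduction to universal examples.

We use the six functors on $\SH$ \cite{Ay07,Ho17}, \cite[Appendix C]{Ho14}. In particular we use localization, base change, continuity, cdh descent and compactness of $\one_S$. Pullback along a torsor under a vector bundle is fully faithful. For a smooth separated morphism $f$ of finite type one has $f_\sharp\one\cong f_!\Th(T_f)$. If $S$ is Noetherian of finite dimension, the pullbacks to the residue fields of $S$ are jointly conservative \cite[Proposition B.3]{BH}.

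For a field $F$ one has $\one^0(F)\cong\GW(F)$ by \cite{Mo} and \cite[Theorem 10.12]{BH}. An element of $\GW(F)$ is nilpotent if and only if its rank and all its signatures vanish \cite[\S31]{EKM}.

\begin{lem}\label{lem:nil}
Let $S$ be Noetherian of finite dimension. An element $a\in\one^0(S)$ that is nilpotent at every point of $S$ is nilpotent. In particular, torsion elements are nilpotent.
\end{lem}
\begin{proof}
The telescope $\one_S[a^{-1}]$ vanishes at every point, so it is zero. Since $\one_S$ is compact, a power of $a$ vanishes. A torsion element has rank and signatures zero at every point.
\end{proof}

\begin{defn}\label{def:J}
The Thom spectrum construction extends to a map $J\colon\bK\to\bPic$ of presheaves of infinite loop spaces \cite[\S16.2]{BH}. We write the groups $\pi_i\bPic(S)$ additively. For $x\in K_0(S)$ we write $\Th(x)$ for a representative of $J(x)$. A finite \'etale morphism $\pi$ has a symmetric monoidal norm functor $\pi_\otimes$, and $\pi_\otimes\Th(x)\cong\Th(\pi_*x)$ \cite[Proposition 3.13 and \S16.2]{BH}. Hence
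\begin{equation}\label{eq:norm}
J(x)=0\quad\Longrightarrow\quad J(\pi_*x)=0 .
\end{equation}

By $\psi^k$ we mean a pointed self-map of the presheaf $\bK$ that induces the usual Adams operation on $K_0$ of quasi-projective $\Z$-schemes. Derived exterior powers \cite{BGMN} and duality provide such a map. We use nothing else about it.
\end{defn}

Let $B_n=\{-n,\dots,n\}\times\Gr(n,2n)$, and let $\xi\in K_0(B_n)$ be the class equal to $a+\cE-n$ on the component with index $a$.

\begin{lem}\label{lem:universal}
Let $S$ be Noetherian of finite dimension.
\begin{enumerate}
\item On schemes of finite type over $S$, the map $J$ factors through $\bK\to\bKH$.
\item Let $A$ be a space, $B$ a smooth $S$-scheme of finite type, and $g\colon A\to B$ a morphism in $\HH(S)$. If $y\in KH_0(B)$ satisfies $J(y)=0$, then $J\circ g^*y\colon A\to\bPic(S)$ is null-homotopic.
\item Let $A$ be a point or a sphere, and let $x\colon A\to\bK(S)$ be a map. There are an $n$ and a morphism $g\colon A\to(B_n)_S$ in $\HH(S)$ such that, for every self-map $\varphi$ of $\bK$, the maps $\varphi\circ x$ and $g^*\varphi(\xi)$ agree in $[A,\bKH(S)]$.
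\end{enumerate}
\end{lem}
\begin{proof}
\textbf{(1)} The presheaf $\bPic$ is a cdh sheaf, and $\bKH$ is the cdh sheafification of $\bK$ \cite[Theorem 6.3]{KST}.

\textbf{(2)} Let $\mathbf F$ be the fiber of $J\colon\bKH\to\bPic$. It is a Nisnevich sheaf. It is $\A^1$-invariant, because $\bKH$ is $\A^1$-invariant and $\bPic(X)\to\bPic(\A^1_X)$ is an inclusion of path components. By assumption $y$ lifts to a map $B\to\mathbf F$. Composing with $g$ in $\HH(S)$ lifts $g^*y$ to $\mathbf F(S)$.

\textbf{(3)} On smooth $S$-schemes the map $\operatorname{colim}_n(B_n)_S\to\bK$ is a motivic equivalence; see \cite[\S4.3]{MV} and the proof of \cite[Theorem 16.13]{BH}. As $A$ is compact in $\HH(S)$, the map $x$ factors in $\HH(S)$ through some $(B_n)_S$. Now compose with $\varphi$ and with the map to the motivic space $\bKH$.
\end{proof}

\section{A mod $k$ Dold theorem over the integers}

The aim of this section is Theorem~\ref{thm:Dold}. We start with a gluing statement. It is a variant of the mod $k$ Dold theorems of \cite{Ad1} and \cite[\S4]{AERY} that needs neither a field nor regularity.

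\begin{lem}\label{lem:glue}
Let $S$ be Noetherian of finite dimension, $M\in\SH(S)$ invertible, $\alpha\colon\one\to M$ a morphism and $n\ge1$. Suppose that $S$ is covered by open sets $U$ with isomorphisms $\theta_U\colon\one_U\to M|_U$ such that $\theta_U^{-1}\alpha-n\in\one^0(U)$ is nilpotent. Then $M^{\wedge e}\cong\one$ for some power $e$ of $n$.
\end{lem}
\begin{proof}
For a power $e$ of $n$, the hypothesis is preserved on replacing $(M,\alpha,n)$ by $(M^{\wedge e},\alpha^{\wedge e},n^e)$. By induction on the size of a finite cover, it suffices to merge two of its members $U$ and $V$ after such replacements. We use the following remark. Given $s$, every sufficiently high power $e$ of $n$ satisfies $n^j\mid\binom ej$ for $0<j<s$.

If $\nu^s=0$, the remark gives $(n+\nu)^e=n^e(1+\nu')$ with $\nu'$ nilpotent. So after a replacement, and after multiplying $\theta_U$ and $\theta_V$ by units, we may assume $\alpha|_U=n\theta_U$ and $\alpha|_V=n\theta_V$.

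Write $\theta_V^{-1}\theta_U=1+\mu$ on $U\cap V$. Then $n\mu=0$, so $\mu$ is nilpotent by Lemma~\ref{lem:nil}. The remark gives $(1+\mu)^e=1$ for a high power $e$ of $n$. By Mayer--Vietoris, $\theta_U^{\wedge e}$ and $\theta_V^{\wedge e}$ are restrictions of one morphism $\theta\colon\one\to M^{\wedge e}$ over $U\cup V$, and $\theta$ is an isomorphism. The element $\theta^{-1}\alpha^{\wedge e}-n^e$ vanishes on $U$ and on $V$, so it is nilpotent by Lemma~\ref{lem:nil}.
\end{proof}

\begin{defn}\label{def:degree}
Let $G=\Gr(r,n)$, and let $x\in K_0(G)$ have rank zero. The standard charts $U_I$ of $G$ are affine spaces over $\Z$, so we may fix trivializations $\theta_I$ of $\Th(x)|_{U_I}$. Let $R\subseteq\C$ be a Noetherian subring, and let $\alpha\colon\one\to\Th(x)$ be a morphism over $G_R$. By homotopy invariance, $\alpha=a_I\theta_I$ on $(U_I)_R$ for some $a_I\in\one^0(R)$. Any two charts have a common $\Z$-point, so the $a_I$ agree up to units.

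Fix one chart $U_I$ and call $a_I$ the \emph{degree} of $\alpha$. The \emph{rank} of $\alpha$ is the image of its degree in $\one^0(\C)=\Z$. Up to sign it can be read off at any complex point of $G_R$. For $R=\Z$, the \emph{signature} of $\alpha$ is the signature of the image of its degree in $\GW(\Q)$.
\end{defn}

The ring $\one^0(\Z)$ has been computed by R\"ondigs \cite{Ro}, but we need only Lemma~\ref{lem:nil} and the following observation. An element of $\one^0(\Z)$ has the same rank at all points of $\Spec\Z$, namely its image in $K_0(\Z)=\Z$ under the unit map of $\mathrm{KGL}$.

\begin{lem}\label{lem:degree}
In the situation of Definition~\ref{def:degree}, let $\alpha$ have rank $\rho\neq0$.
\begin{enumerate}
\item If $R=\Q(\sqrt{-1})$, then a power of $\rho$ kills $J(x|_{G_R})$.
\item If $R=\Z$ and $\alpha$ has signature $\sigma\ne0$, then a power of $\rho\sigma$ kills $J(x)$.
\end{enumerate}
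\end{lem}
\begin{proof}
Let $a$ be the degree of $\alpha$. In case (1) the element $a-\rho$ is nilpotent. In case (2) the element $(a-\rho)(a-\sigma)$ is nilpotent at every point, hence nilpotent. So there is $c\in\one^0(R)$ such that $ca$ is a power of $|\rho|$, respectively of $|\rho\sigma|$. On every chart, $c\alpha$ is this integer times a trivialization. Apply Lemma~\ref{lem:glue}.
\end{proof}

\begin{thm}\label{thm:Dold}
Let $G=\Gr(r,n)$, and let $x\in K_0(G)$ have rank zero. Suppose that there is a morphism $\alpha\colon\one\to\Th(x)$ in $\SH(G)$ whose rank $\rho$ is prime to $\ell$. Then $J(x)$ has finite order prime to $\ell$.
\end{thm}
\begin{proof}
\textbf{[$\ell=2$]} Rank and signature have the same parity, so Lemma~\ref{lem:degree}(2) applies.

\textbf{[$\ell$ odd]} By Lemma~\ref{lem:degree}(1) there is $e\ge1$, prime to $\ell$, with $J(ex)=0$ over $G_{\Q(\sqrt{-1})}$. Applying \eqref{eq:norm} to $G_{\Q(\sqrt{-1})}\to G_\Q$ shows that $M=\Th(2ex)$ is trivial over $G_\Q$. By continuity there is an isomorphism $\beta_0\colon\one\to M$ over $G_{\Z[1/N]}$ for some $N>1$.

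Let $i\colon G_{\Z/N}\to G$ be the closed complement. The obstruction to extending $\beta_0$ over $G$ lies in the $\one^0(\Z/N)$-module $\Hom(\one,i^!M[1])$. The element $\varepsilon=1-\langle-1\rangle$ is nilpotent in $\one^0(\Z/N)$ by Lemma~\ref{lem:nil}. So for some $m\ge1$ the morphism $\varepsilon^m\beta_0$ extends to a morphism $\beta\colon\one\to M$ over $G$. It has rank $0$ and signature $\pm2^m$. Therefore
\[
(1+\langle-1\rangle)\,\alpha^{\wedge2e}+\beta\colon\one\to M
\]
has rank $\pm2\rho^{2e}$ and signature $\pm2^m$. By Lemma~\ref{lem:degree}(2), the element $2eJ(x)$ has finite order prime to $\ell$.
\end{proof}

\section{Brown's trick without duality}

Brown's trick turns a trivialization of a spherical fibration on the total space of a bundle into a morphism on the base, by composing with a transfer. In this section we build the required transfer from an Euler class. The \emph{Euler class} $e(\cQ)\colon\one\to\Th(\cQ)$ of a vector bundle is induced by its zero section. It is zero if $\cQ$ has a nowhere vanishing section.

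\begin{lem}\label{lem:transfer}
Let $S$ be of finite type over $\Z$, and let $f\colon X\to S$ be smooth of relative dimension $\delta$. Let $j\colon X\to\Xb$ be an open immersion into a projective $S$-scheme, with complement $i\colon D\to\Xb$. Let $\cQ$ be a vector bundle over $\Xb$ such that $\cQ|_X\cong T_f$ and $i^*e(\cQ)=0$.

If $x\in K_0(S)$ has rank zero and $J(f^*x)=0$, then there is a morphism $\alpha\colon\one_S\to\Th(x)$ with the following property. For every $s\in S(\C)$ with $X_s$ connected, $s^*\alpha$ has rank $\pm\int_Zc_\delta(\cQ)$, where $Z$ is the closure of $X_s$ in $\Xb_s$.
\end{lem}
\begin{proof}
By the localization sequence $j_!j^*\to\mathrm{id}\to i_*i^*$, the Euler class lifts to a morphism $\one_{\Xb}\to j_!\Th(T_f)$. Pushing forward to $S$, we get
\[
\tau\colon\one_S\to f_!\Th(T_f)\cong f_\sharp\one_X .
\]
Choose an isomorphism $\phi\colon\one_X\to f^*\Th(x)$. Let $\hat\phi\colon f_\sharp\one_X\to\Th(x)$ be its adjoint, and put $\alpha=\hat\phi\circ\tau$.

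This construction commutes with base change to $s$. The rank of $s^*\alpha$ is the degree of its Betti realization, and Betti realization commutes with the six functors on constructible objects \cite{Ay10}. Thus $s^*\tau$ realizes to a class in
\[
H_0(X_s(\C);\Z)\cong H^{2\delta}_c(X_s(\C);\Z)\cong\Z
\]
whose image in $H^{2\delta}(\Xb_s(\C);\Z)$ is $c_\delta(\cQ)$. Pairing with the fundamental class of $Z$ shows that this integer is $\int_Zc_\delta(\cQ)$. Finally, $\phi$ realizes to a unit of $H^0(X_s(\C);\Z)=\Z$.
\end{proof}

For the rest of this section, let $\zeta$ be a primitive $\ell$-th root of unity. Let $S$ be a smooth projective $\Z[\zeta]$-scheme, and let $\cE$ be a vector bundle of rank $r=\ell m$ over $S$, with $m\ge1$. We omit pullbacks of $\cE$ from the notation. Put
\[
c_i=\frac{\zeta^i-1}{\zeta-1}\in\Z[\zeta],\qquad i\in\Z/\ell .
\]
Then $c_0=0$, $c_1=1$ and $c_{i+1}=\zeta c_i+1$. For $i\neq j$ the difference $c_i-c_j$ is a cyclotomic unit. These numbers are familiar from Kummer--Artin--Schreier theory. Unlike the powers of $\zeta$, they stay distinct in characteristic $\ell$.

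\begin{defn}\label{def:X}
Let $X'$ be the smooth affine $S$-scheme of decompositions $\cE=\bigoplus_{i\in\Z/\ell}\cE_i$ into summands of rank $m$. Let $e_i$ be the corresponding projectors. The group $\Z/\ell$ acts freely on $X'$ by shifting the indices. Let $\pi\colon X'\to X$ be the quotient, and $f\colon X\to S$ the projection. Then $\pi$ is finite \'etale, and $f$ is smooth and affine with geometrically connected fibers. Moreover
\begin{equation}\label{eq:push}
f^*\cE\cong\pi_*\cE_0 .
\end{equation}

Consider the endomorphism $a=\sum_ic_ie_i$ over $X'$. The shift sends $a$ to $\zeta a+1$. So the line subbundle $\cM\subseteq\cEnd(\cE)/\cO$ spanned by $a$ descends to $X$. The subbundle $\cC=\bigoplus_i\cEnd(\cE_i)\subseteq\cEnd(\cE)$ descends as well. Together they define a morphism from $X$ to a product $P$ of two Grassmann bundles over $S$.

Choose a projective compactification $\Xb_0$ of $X$ over $S$. Let $\Xb$ be the reduced closure of $X$ in $\Xb_0\times_SP$, and put $D=\Xb-X$. Then $\cM$ and $\cC$ extend to subbundles over $\Xb$. The relation $[\cC,\cM]=0$ holds over $X$, hence over $\Xb$. Let
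\[
\cQ=\cC^\perp\subseteq\cEnd(\cE)
\]
be the orthogonal complement of $\cC$ for the trace form. It is dual to $\cEnd(\cE)/\cC$. Over $X$ we have $\cEnd(\cE)=\cC\oplus\cC^\perp$, and the infinitesimal action of $\GL(\cE)$ identifies $\cEnd(\cE)/\cC$ with $T_f$. Thus $\cQ|_X\cong T_f$.
\end{defn}

\begin{lem}\label{lem:boundary}
At every point $z\in D$, after an extension of the residue field, the line $\cM$ is spanned by the class of a nilpotent endomorphism.
\end{lem}
\begin{proof}
Choose a valuation ring $V$ with algebraically closed fraction field $F$, and a morphism $\Spec V\to\Xb$ that sends the generic point into $X$ and the closed point to $z$. Lift the generic point to $X'$. This gives $a=\sum c_ie_i\in\End(\cE_F)$.

A generator of $\cM_V$ is represented by an element of $\End(\cE_V)$ of the form $ta+b$, with $t,b\in F$. Its eigenvalues $tc_i+b$ are integral over $V$, so they lie in $V$. Taking $i=0,1$ gives $b,t\in V$. So $ta\in\End(\cE_V)$ also represents a generator.

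Suppose that $t$ is a unit. Then $a\in\End(\cE_V)$, and hence
\[
e_i=\prod_{j\neq i}\frac{a-c_j}{c_i-c_j}\in\End(\cE_V).
\]
So the generic point extends to a $V$-point of $X$. As $\Xb$ is separated, this contradicts $z\in D$. Therefore $t$ lies in the maximal ideal of $V$. So do all the eigenvalues $tc_i$ of $ta$, and the reduction of $ta$ is nilpotent.
\end{proof}

\begin{lem}\label{lem:moment}
The Euler class $e(\cQ)$ restricts to zero on $D$.
\end{lem}
\begin{proof}
Let $Y\to\Xb$ be the scheme of retractions of $\cM\subseteq\cEnd(\cE)/\cO$. It is a torsor under a vector bundle. Locally on $Y$, let the endomorphism $a$ represent a generator of $\cM$. The universal retraction then has the form $w\mapsto\tr(wc)\,a$ for a unique endomorphism $c$, and $\tr(c)=0$, $\tr(ac)=1$. Put
\[
y=[a,c].
\]
Adding a scalar to $a$ changes neither $c$ nor $y$. Multiplying $a$ by a unit divides $c$ by that unit. So $y$ is a global section of $\cEnd(\cE)$ over $Y$. For every endomorphism $h$ we have
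\[
\tr(hy)=\tr([h,a]\,c).
\]
Taking $h$ in $\cC$ shows that $y$ is a section of $\cQ$.

At a point of $Y$ over $D$ we may, after a field extension, take $a$ to be nilpotent, by Lemma~\ref{lem:boundary}. Choose a Jordan basis $(v_j)$, so that each $av_j$ is $v_{j+1}$ or $0$. Define $h$ by $hv_j=jv_j$. Then $[h,a]=a$ in every characteristic, so $\tr(hy)=\tr(ac)=1$. Thus $y$ vanishes nowhere on $Y|_D$, and $e(\cQ)$ is zero there. The claim follows because pullback along $Y|_D\to D$ is fully faithful.
\end{proof}

\begin{lem}\label{lem:chern}
Let $s\in S(\C)$, let $Z$ be the closure of $X_s$ in $\Xb_s$, and let $\delta=\dim X_s$. Then $\int_Zc_\delta(\cQ)=\pm\chi$, where $\chi=\dfrac{r!}{\ell\,(m!)^\ell}$.
\end{lem}
\begin{proof}
Choose an endomorphism $h$ of $\cE_s$ with $r$ distinct eigenvalues. It defines a section of $\cEnd(\cE)/\cC\cong\cQ^\vee$ over $Z$, which vanishes exactly where $h\in\cC$. This does not happen on $D$. Indeed, there $h$ would commute with a nonzero nilpotent endomorphism by Lemma~\ref{lem:boundary}, whereas the centralizer of $h$ consists of diagonal matrices.

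On $X'_s$ the zeros are the decompositions whose summands are spanned by eigenvectors of $h$. There are $r!/(m!)^\ell$ of them, so there are $\chi$ zeros on $X_s$. Each zero is nondegenerate, since $\operatorname{ad}h$ is invertible on $\bigoplus_{i\ne j}\Hom(\cE_i,\cE_j)$.
\end{proof}

\begin{thm}\label{thm:Brown}
Let $r=\ell^s$ with $s\ge1$, and let $G=\Gr(r,n)$. Let $X\to G_{\Z[\zeta]}$ be the scheme of Definition~\ref{def:X} for the tautological bundle. Suppose that $x\in K_0(G)$ has rank zero and that $J(x|_X)$ has finite order prime to $\ell$. Then $J(x)$ has finite order prime to $\ell$.
\end{thm}
\begin{proof}
Replacing $x$ by a multiple prime to $\ell$, we may assume $J(x|_X)=0$. Lemmas~\ref{lem:transfer}, \ref{lem:moment} and~\ref{lem:chern} give a morphism $\alpha'\colon\one\to\Th(x)$ over $G_{\Z[\zeta]}$ of rank $\rho'=\pm\chi$. This rank is prime to $\ell$, because $v_\ell(\ell^s!)=1+\ell\,v_\ell(\ell^{s-1}!)$.

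The morphism $q\colon\Spec\Z[\zeta]\to\Spec\Z$ is finite and flat, and $\Spec\Z[\zeta]$ is cut out in $\A^1_\Z$ by one equation. So the virtual tangent bundle of $q$ is trivial, and its fundamental class \cite[Theorem 4.1.4]{DJK} gives a trace $q_*\one\to\one$. This trace is compatible with Tor-independent base change. Over $\C$ it is the sum over the $\ell-1$ points of the fiber. Pull it back to $G$ and form the composite
\[
\alpha\colon\one\to q_*\one\xrightarrow{q_*\alpha'}q_*q^*\Th(x)\cong\Th(x)\wedge q_*\one\to\Th(x).
\]
The degree of $\alpha'$ lies in $\one^0(\Z[\zeta])$. Its rank can be computed in $\GW(\Q(\zeta))$, so it is the same under all $\ell-1$ complex embeddings. Hence $\alpha$ has rank $(\ell-1)\rho'$, and Theorem~\ref{thm:Dold} applies.
\end{proof}

\section{Adams' conjecture}\label{sec:Adams}

We can now run the induction on the rank. We need the Adams--Riemann--Roch theorem \cite[Theorem V.7.6]{FL} in the following case. If $\pi\colon X'\to X$ is a finite \'etale morphism of quasi-projective $\Z$-schemes and $y\in K_0(X')$, then
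\begin{equation}\label{eq:ARR}
\psi^k\pi_*y=\pi_*\psi^ky\quad\text{in }K_0(X)[\tfrac1k].
\end{equation}
Negative $k$ are included, since the trace form shows that $\pi_*$ commutes with duality.

\begin{lem}\label{lem:local}
Let $\cE$ be a vector bundle over a quasi-projective $\Z$-scheme $S$, and let $\ell\nmid k$. Then $J(\psi^k\cE-\cE)$ has finite order prime to $\ell$.
\end{lem}
\begin{proof}
Adding trivial summands to $\cE$ does not change $x=\psi^k\cE-\cE$. So we may assume that $\cE$ has constant rank $\ell^s$. We use induction on $s$.

For fixed $s$ it suffices to treat the tautological bundles over the Grassmannians $G=\Gr(\ell^s,n)$. Indeed, by Jouanolou's trick there is a torsor $W\to S$ under a vector bundle with $W$ affine. The bundle $\cE|_W$ is pulled back from such a Grassmannian, and $\pi_0\bPic(S)\to\pi_0\bPic(W)$ is injective.

\textbf{[$s=0$]} Here $\cE=\cL$ is a line bundle. The $k$-th power map $\cL-0\to\cL^{\otimes k}-0$ is defined for either sign of $k$. Passing to the cofibers of the projections to $G$, it induces a morphism $\Th(\cL)\to\Th(\cL^{\otimes k})$. The resulting morphism $\one\to\Th(x)$ has rank $\pm k$. Apply Theorem~\ref{thm:Dold}.

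\textbf{[$s\ge1$]} Let $\pi\colon X'\to X$ be as in Definition~\ref{def:X}, over $G_{\Z[\zeta]}$. The bundle $\cE_0$ over $X'$ has rank $\ell^{s-1}$. Put $y=\psi^k\cE_0-\cE_0$. By induction $J(y)$ has finite order prime to $\ell$, and by \eqref{eq:norm} so does $J(\pi_*y)$. By \eqref{eq:push} and \eqref{eq:ARR}, the class $x|_X-\pi_*y$ is killed by a power of $k$. So $J(x|_X)$ has finite order prime to $\ell$. Apply Theorem~\ref{thm:Brown}.
\end{proof}

\begin{thm}\label{thm:Adams}
Let $S$ be a quasi-compact quasi-separated scheme, $k\ne0$, $i\ge0$ and $x\in K_i(S)$. Then there is an $N\ge0$ such that $k^NJ(\psi^kx-x)=0$ in $\pi_i\bPic(\SH(S))$.
\end{thm}
\begin{proof}
By Noetherian approximation and continuity of $K$-theory \cite[C.9 and 3.20]{TT}, the class $x$ is pulled back from a scheme of finite type over $\Z$. So we may assume that $S$ is such a scheme. Represent $x$ by a map $A\to\bK(S)$, where $A$ is a point if $i=0$ and the $i$-sphere otherwise. Choose $g\colon A\to(B_n)_S$ as in Lemma~\ref{lem:universal}(3).

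On each component of $B_n$ we have $\psi^k\xi-\xi=\psi^k\cE-\cE$. By Lemma~\ref{lem:local}, the element $J(\psi^k\xi-\xi)$ has finite order, and this order is prime to every $\ell\nmid k$. So $J(k^N(\psi^k\xi-\xi))=0$ for some $N$. By Lemma~\ref{lem:universal}(2) and (3), the map $A\to\bPic(S)$ representing $k^NJ(\psi^kx-x)$ is null-homotopic. As $\bPic(S)$ is an infinite loop space, its class in $\pi_i$ vanishes.
\end{proof}

Betti realization shows that $J(x)=0$ implies the corresponding topological statement. On Grassmannians the converse holds up to a factor $2$.

\begin{cor}\label{cor:top}
Let $G=\Gr(r,n)$, and let $x\in K_0(G)$ have rank zero. If the stable spherical fibration of $x$ over $G(\C)$ is trivial, then $2J(x)=0$ in $\pi_0\bPic(\SH(G))$.
\end{cor}
\begin{proof}
The group $K_0(G)\cong KU^0(G(\C))$ is finitely generated. So by Theorem~\ref{thm:Adams} there are integers $N_k\ge1$, for $k\in\Z$, such that $J$ kills $k^{N_k}(\psi^k-1)K_0(G)$. Adams proved that, for any choice of the $N_k$, the kernel of the topological $J$-homomorphism of a finite complex lies in $\sum_kk^{N_k}(\psi^k-1)KO^0$ \cite[II, Theorem 6.1, and III, Theorem 1.1]{Ad2}. Apply this to the realification of $x$ and complexify. We get $J(x+\psi^{-1}x)=0$. Finally, $J(\psi^{-1}x)=J(x)$ by Theorem~\ref{thm:Adams} for $k=-1$.
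\end{proof}

\section{The optimal exponent}

In this section we apply Theorem~\ref{thm:Adams} for all $k$ at once to bound the order of $J(x)$. For $m\ge1$ put
\[
\sigma_m=\sum_{j=1}^m(-1)^{m-j}\binom mj\psi^j .
\]
If $x=\sum_i(\cL_i-1)$ for line bundles $\cL_i$, then $\sigma_m(x)=\sum_i(\cL_i-1)^m$.

\begin{lem}\label{lem:bound}
Let $S$ be Noetherian of finite dimension, and let $x\in K_0(S)$ have rank zero. If $J(\sigma_mx)=0$ for all $m>d$, then $b_dJ(x)=0$.
\end{lem}
\begin{proof}
Let $L=1+t$ be a variable. Define a homomorphism $\Phi\colon t\Z[t]\to\pi_0\bPic(S)$ by $\Phi(L^j-1)=J(\psi^jx)$ for $j\ge1$. Then $\Phi(t^m)=J(\sigma_mx)$. So $\Phi$ factors through $t\Z[t]/t^{d+1}\Z[t]$, and its image $\Gamma$ is finitely generated.

Fix a prime $p$ and an integer $u>0$ prime to $p$. By Lemma~\ref{lem:universal}(3), the classes $\psi^u\psi^jx$ and $\psi^{uj}x$ agree in $KH_0(S)$. So by Theorem~\ref{thm:Adams} the element $\Phi(L^{uj}-L^j)$ is killed by a power of $u$, and it vanishes in $\Gamma\otimes\Z_p$. Such $u$ are dense in $\Z_p^\times$. Hence $\Phi\otimes\Z_p$ factors through the module $C$ of Theorem~\ref{thm:app}, which is killed by $b_d$. As $p$ was arbitrary, $b_d\Gamma=0$.
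\end{proof}

\begin{thm}\label{thm:optimal}
Let $S$ be a Noetherian scheme of dimension at most $d$, let $x\in K_0(S)$ and $k\neq0$.
\begin{enumerate}
\item If $x$ has rank zero, then $b_dJ(x)=0$.
\item One has $b_d(k)\,J(\psi^kx-x)=0$.
\item For $S=\PP^d_\C$ and $x=\cO(1)-1$, the elements $J(x)$ and $J(\psi^kx-x)$ have orders exactly $b_d$ and $b_d(k)$.
\end{enumerate}
\end{thm}
\begin{proof}
\textbf{(1)} Let $m>d$, and choose $g$ as in Lemma~\ref{lem:universal}(3). Since $x$ has rank zero, $g$ factors through the component $G=\{0\}\times\Gr(n,2n)$. By the splitting principle, $\sigma_m(\cE-n)$ is a homogeneous polynomial of degree $m$ in the $K$-theoretic Chern classes of $\cE^\vee$, where $c_1(\cL)=1-\cL^\vee$. So it lies in the image of
\[
\mathrm{MGL}^{2m,m}(G)\to\mathrm{KGL}^{2m,m}(G)\cong KH_0(G);
\]
recall that $\mathrm{KGL}$ represents $KH$ \cite{Ci}. Pulling back along $g$, we see that the image of $\sigma_mx$ in $KH_0(S)$ comes from $\mathrm{MGL}^{2m,m}(S)$.

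We now use the stable connectivity theorem over a base \cite[Theorem V]{Dr}. It says that if $S$ is Noetherian of dimension at most $d$ and $E\in\SH(S)$ is connective, then $E^{a,b}(S)=0$ for $a-b>d$. As $\mathrm{MGL}$ is connective, $\mathrm{MGL}^{2m,m}(S)=0$. Hence $J(\sigma_mx)=0$ by Lemma~\ref{lem:universal}(1), and Lemma~\ref{lem:bound} applies.

\textbf{(2)} The class $\psi^kx-x$ has rank zero. Its image under $J$ is killed by $b_d$, by (1), and by a power of $k$, by Theorem~\ref{thm:Adams}.

\textbf{(3)} The Betti realization of $J(x)$ has order $b_d$ \cite{AT,AW}. By (1), so does $J(x)$. For the second claim we may assume $k>0$, since $J\circ\psi^{-1}=J$. Let $F\colon\PP^d\to\PP^d$ raise the coordinates to the $k$-th power, so that $F^*=\psi^k$ on $K_0$. Then $F^*$ acts on the finite group $\Gamma=J(\widetilde K_0(\PP^d_\C))$. Let $p\mid k$. As $\psi^kx$ is divisible by $x^p$ modulo $p$, the map $F^*$ is nilpotent on $\Gamma/p$. So $F^*-1$ is an automorphism of the $p$-primary part of $\Gamma$. Hence the $p$-primary parts of $J(x)$ and of $J(\psi^kx-x)=(F^*-1)J(x)$ have the same order.
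\end{proof}

\begin{cor}[James periodicity]\label{cor:James}
Let $d\ge0$, $m\ge1$ and $b=b_d$. In $\SH(\Z)$, and hence over every base, there is an isomorphism
\[
\Sigma^\infty\bigl(\PP^{m+b+d}/\PP^{m+b-1}\bigr)\cong\Sigma^{2b,b}\,\Sigma^\infty\bigl(\PP^{m+d}/\PP^{m-1}\bigr).
\]
\end{cor}
\begin{proof}
For $x=\cO(1)-1\in K_0(\PP^d_\Z)$ we have $\sigma_jx=x^j=0$ for $j>d$. So $bJ(x)=0$ by Lemma~\ref{lem:bound}. By homotopy purity, $\Sigma^\infty(\PP^{m+d}/\PP^{m-1})\cong p_\sharp\Th(m\otimes\cO(1))$, where $p\colon\PP^d_\Z\to\Spec\Z$ is the projection. Apply $p_\sharp$ to the isomorphism $\Th((m+b)\otimes\cO(1))\cong\Sigma^{2b,b}\Th(m\otimes\cO(1))$.
\end{proof}

\appendix
\section{Coinvariants of the Adams operations on projective space}\label{app}

Here we prove the algebraic statement used in Lemma~\ref{lem:bound}. It is a version, for the complex Adams relations alone, of the computation of Adams and Walker \cite{AW}. The proof uses Dwork's logarithm.

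Fix a prime $p$. Let $O=\Z_p[[t]]$ and $L=1+t$. For $u\in\Z_p$, let $\psi^u$ act on $O$ and on $\Q_p[[t]]$ by $L\mapsto L^u$.

\begin{thm}\label{thm:app}
The module $C=tO\big/\bigl(t^{d+1}O+\sum_{u\in\Z_p^\times}(\psi^u-1)tO\bigr)$ is killed by $b_d$.
\end{thm}
\begin{proof}
Put $n=b_d$. The finitely generated $\Z_p$-module $C$ is spanned by the classes of the $L^j-1$, $j\ge1$, and $L^j-1=(\psi^p)^{v_p(j)}t$ in $C$. The operator $\psi^p$ is nilpotent on $C/p$. For $g\in tO$ put
\[
\mu(g)=-\frac1p\sum_{\omega^p=1}g|_{L=\omega}.
\]
Then $\mu(L^j-1)$ is $1$ if $p\nmid j$ and $0$ otherwise. Approximating $g$ by polynomials, we see that the class of $g$ lies in $\mu(g)t+\psi^pC+pC$. By Nakayama's lemma, $g$ generates $C$ over $\Z_p[\psi^p]$ whenever $\mu(g)$ is a unit. So it suffices to find such a $g$ with $ng=0$ in $C$.

For $f\in1+t\Q_p[[t]]$ put $\lambda(f)=(1-\frac1p\psi^p)\log f$. This is a homomorphism that commutes with all $\psi^u$, and $\lambda(L)=0$. It maps $1+tO$ into $tO$, since $f^p/\psi^pf\in1+ptO$ for $f\in1+tO$. Let $h=(\log L)/t$ and $z=\lambda(h)$. We claim that
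\begin{equation}\label{eq:denominators}
z\in tO+\sum_{i\ge1}q_iO,\qquad\text{where } q_i=\frac{t^{(p-1)i}}{i\,p^i}.
\end{equation}
Here infinite $t$-adically convergent sums are allowed.

To see this, sort the terms of $h=\sum_j(-t)^j/(j+1)$ by $v_p(j+1)$. This gives $h=h_0(1+\sum_{s\ge1}z_s)$ with $h_0\in1+tO$ and $z_s\in p^{-s}t^{p^s-1}O$. The series $\log(1+\sum z_s)$ is a sum of terms
\[
\pm\frac{(i_1+i_2+\dots-1)!}{i_1!\,i_2!\cdots}\prod_sz_s^{i_s}.
\]
The numerical factor becomes an integer on multiplication by any $i_s$, hence on multiplication by $i=\sum_ss\,i_s$. As $p^s-1\ge s(p-1)$, the term lies in $q_iO$. Moreover $\psi^pt\in t^pO+ptO$, which gives $\frac1p\psi^p(q_iO)\subseteq q_{pi}O+q_iO$. Together with $\lambda(h_0)\in tO$, this proves \eqref{eq:denominators}. By the definition of $n$, the coefficients of $nz$ in degrees at most $d$ are therefore integral.

Let $u=1+p$ if $p$ is odd and $u=5$ if $p=2$. Then $\theta=h/\psi^uh=(L^u-1)/(ut)$ lies in $1+tO$. So
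\[
g=\lambda(\theta)=(1-\psi^u)z\in tO .
\]
At a $p$-th root of unity $\omega\ne1$ we have $\theta|_{L=\omega}=1/u$, and hence $g|_{L=\omega}=-\log u$. Thus $\mu(g)=(1-\frac1p)\log u$.

\textbf{[$p$ odd]} Here $\mu(g)$ is a unit. Let $y\in tO$ be the truncation of $nz$ to degrees at most $d$. Then $ng\equiv(1-\psi^u)y$ modulo $t^{d+1}O$, so $ng=0$ in $C$.

\textbf{[$p=2$]} Here $v_2(\mu(g))=1$, and we use $\psi^{-1}$ to recover the factor $2$. Put $w=L+L^{-1}-2=t^2/L$ and $O^+=\Z_2[[w]]$. Then $O=O^+\oplus O^+t$ and $tO=wO^+\oplus O^+t$. The map $T=1+\psi^{-1}$ is given by $T(a+bt)=2a+bw$ for $a,b\in O^+$. So $T\colon tO\to wO^+$ is surjective, with kernel $O^+(w-2t)=(\psi^{-1}-1)(O^+t)$. The image $\mathfrak a=T(t^{d+1}O)$ is the ideal $(w^{j+1})$ if $d=2j$, and the ideal $(2w^j,w^{j+1})$ if $d=2j-1$.

Since $\psi^{-1}h=Lh$, the series $z$ and $g$ are fixed by $\psi^{-1}$. So they are power series in $w$. Write $g=Tg'$ with $g'\in tO$. Then $\mu(g')=\mu(g)/2$ is a unit. To show that $ng'=0$ in $C$, it suffices to show that $ng\in\mathfrak a+(1-\psi^5)wO^+$.

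Write $nz=\sum_{i\ge1}a_iw^i$. As $w^i\in t^{2i}(1+tO)$, the coefficients $a_i$ with $2i\le d$ are integral. Put $y=\sum_{2i\le d}a_iw^i\in wO^+$. The series
\[
ng-(1-\psi^5)y=(1-\psi^5)\sum_{2i>d}a_iw^i
\]
lies in $O^+$. If $d=2j$, it is divisible by $w^{j+1}$, and we are done.

If $d=2j-1$, its first term is $(1-5^{2j})a_jw^j$, and we must show that the coefficient is even. Modulo $\Z_2$, the number $a_j$ is the coefficient of $t^{2j}$ in $nz$. By \eqref{eq:denominators} it lies in $\Z_2+\frac{n}{2j\cdot2^{2j}}\Z_2$. Since $v_2(n)\ge2j-1$, we get $v_2(a_j)\ge-1-v_2(2j)$. As $v_2(5^{2j}-1)=2+v_2(2j)$, the coefficient is even.
\end{proof}

\end{document}
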